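\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\renewcommand{\subsection}[1]{\medskip\noindent\refstepcounter{subsection}{\bf (\arabic{section}\alph{subsection}) #1.}}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Def}{\mathit{Def}}
\newcommand{\HH}{\mathit{HH}}
\newcommand{\QH}{\mathit{QH}}
\newcommand{\Fuk}{\mathit{Fuk}}
\newcommand{\DPic}{\mathit{DPic}}
\renewcommand{\hom}{\mathit{hom}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{claim*}{Claim}

\begin{document}

\title{\bf Flux groups in higher degrees}
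\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We associate to a closed symplectic manifold a discrete subgroup of each of its odd degree real cohomology groups, which records the periods of flows on the Fukaya category. These groups can be nontrivial for simply connected manifolds, which answers a question of Seidel. Discreteness comes from an analogue of the flux conjecture, valid for every proper $\bZ/2$-graded $A_\infty$-category over the Novikov field.
\end{abstract}

\section*{Introduction}

{\bf Motivation.}
Let $M$ be a closed symplectic manifold. A class in $H^1(M;\bR)$ generates a flow, unique up to Hamiltonian isotopy. The classes whose time-one map is Hamiltonian make up the flux group, and Ono \cite{ono} proved the conjecture that this group is discrete. Seidel \cite{seidel} asked whether the groups $H^{2k-1}(M;\bR)$, $k>1$, contain subgroups of the same nature, which need not vanish when $H^1(M;\bR)$ does.

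His partial answer regards odd degree classes as vector fields on the Fukaya category, and singles out those whose integral curves are parametrized by a given elliptic curve. This produces a subset of Hochschild cohomology, which depends on the curve. He points out in \cite[Remark 1.26]{seidel} that this subset is not known to be a group, and that it measures double periodicity where single periodicity would be the natural notion. He proposes to use thin non-archimedean annuli instead. We carry out that proposal and prove the counterpart of Ono's theorem. The outcome is the following (Theorem \ref{th:real}).
\begin{quote}\it
For every closed symplectic manifold $M$ and every $k \geq 1$, the periods of flows on the Fukaya category determine a discrete subgroup
\[
\Gamma^{2k-1}(M) = \textstyle\bigoplus_{w \in \bR} \Gamma^{2k-1}_w(M) \subset H^{2k-1}(M;\bR).
\]
This group, and its decomposition by the weight $w$, are invariant under symplectic isomorphisms.
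\end{quote}

{\bf The examples.}
Write $T$ for the two-torus of area $1$, and $K$ for a quartic $K3$ surface containing $T$ as an elliptic curve. For products of copies of $T$ and $K$, we find that $\Gamma^1$ is the classical flux group, and that the higher groups vanish. Blowing up moves flux into higher degrees (Corollary \ref{th:examples}):
\begin{quote}\it
For even $k \geq 2$, let $B_k$ be a small blowup of $K^k$ along $T^k$. This manifold is simply connected, and $\Gamma^{2k-1}(B_k) \cong \bZ^{2k}$. For instance, the eight-manifold $B_2$ has $\Gamma^3(B_2) = H^3(B_2;\bZ)$.
\end{quote}
Like the classical flux group, the higher ones are not determined by the deformation class and cohomology class of the symplectic form. We show this for the two simply connected $28$-manifolds constructed in \cite{seidel}, which turn out to differ in degree $15$ (Corollary \ref{th:pair}).

{\bf The invariant.}
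Take a proper $\bZ/2$-graded $A_\infty$-category $A$ over the Novikov field $R$, and a finite-dimensional subspace $V$ of its odd Hochschild cohomology. Call $x \in V$ {\em integral} if it generates an analytic family of autoequivalences, parametrized by a thin annulus around the unit circle and acting trivially on $V$. Integral classes form a group $\Lambda$, and the families combine into a homomorphism to the derived Picard group,
\[
\Phi: \Lambda \otimes_\bZ R^\times \longrightarrow \DPic(A).
\]
One should think of $\Lambda$ as $H^1(M;\bZ)$. The valuation of an element of $\Lambda \otimes R^\times$ then plays the role of the flux of an isotopy, and its unitary part that of a local system. Accordingly, the {\em flux group} is $\Gamma = \val(\ker \Phi) \subset \Lambda \otimes \bR$. Our main result is this (Theorem \ref{th:main}):
\begin{quote}\it
$\Lambda$ is finitely generated, $\Lambda \otimes_\bZ R \rightarrow V$ is injective, and $\Gamma$ is discrete in $\Lambda \otimes \bR$.
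\end{quote}
No smoothness or generation hypothesis is imposed on $A$, which matters because such properties are unknown for most Fukaya categories. The injectivity statement is what allows us to pass from quantum cohomology to real cohomology without losing discreteness.

The use of connections on morphism spaces is taken from \cite{seidel}. Analytic families of Floer complexes go back to Fukaya \cite{fukaya}; see also \cite{abouzaid}. Kartal has used group-like families of bimodules to construct flux invariants of mapping torus categories \cite{kartal1}, and to study the action of $H^1(M)$ on smooth monotone Fukaya categories \cite{kartal2,kartal3}. For derived Picard groups in the $\bZ$-graded setting see \cite{keller,tv,yekutieli}, and for closed surfaces see \cite{wz}. Smith and Ward \cite{sw} have recently used $H^3$ in a different way, to obtain non-isotopic symplectic forms on simply connected manifolds.

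Three limits of the results should be stated. First, we do not prove that $\Gamma^1(M)$ is the classical flux group in general. Our groups only see those summands of quantum cohomology which the Fukaya category detects. Secondly, the examples cover only even $k$. Thirdly, we construct no new Floer-theoretic foundations. The symplectic statements use Fukaya categories as set up in \cite[Section 5]{seidel}, and rest on the computations made in that paper, including the work of Abouzaid, Fukaya, Oh, Ohta and Ono quoted there. The algebraic results are independent of all this.

{\bf Structure of the paper.}
Section \ref{sec:families} contains the tools for comparing the fibres of a family. The central one is Proposition \ref{th:transport}, which rests on a non-archimedean version of Kronecker's density theorem. Section \ref{sec:flows} defines flux groups and proves that they are discrete. Section \ref{sec:symplectic} applies this to symplectic manifolds.

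\section{Families over annuli}\label{sec:families}

We work over the Novikov field $R$ of series $\sum_j a_j \hbar^{m_j}$, with $a_j \in \bC$ and real exponents $m_j \rightarrow \infty$. It is algebraically closed, and complete for the valuation $\val$ given by the lowest exponent. All gradings are by $\bZ/2$ unless otherwise specified.

\subsection{Laurent series}
A {\em box} $Q \subset \bR^n$ is a product of compact intervals, which may have length zero. By a {\em point over $Q$} we mean an $s \in (R^\times)^n$ with $\val(s) \in Q$. Let $\OO_Q$ be the ring of Laurent series in $z_1,\dots,z_n$ which converge at all such points. This affinoid algebra is a regular Noetherian domain of dimension $n$, and its maximal ideals are the ideals $(z_1-s_1,\dots,z_n-s_n)$, see \cite{bgr}. For $c \in R^n$, we have the derivation
\[
\partial_c = \textstyle\sum_i c_i\, z_i\, \partial/\partial z_i.
\]
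We call $c$ {\em irrational} if its entries are linearly independent over $\bQ$.

\begin{lemma}\label{th:kronecker}
If $c$ is irrational and $s$ is a point over $Q$, the Taylor homomorphism
\begin{equation}\label{eq:taylor}
\OO_Q \longrightarrow R[[t]], \qquad g \longmapsto \textstyle\sum_j (\partial_c^j g)(s)\, t^j/j!
\end{equation}
is injective.
\end{lemma}

\begin{proof}
For $g = \sum_m g_m z^m$ we have $(\partial_c^j g)(s) = \sum_m g_m s^m \langle c,m\rangle^j$. The numbers $\langle c,m \rangle$ are distinct, and $g_m s^m \rightarrow 0$. It is therefore enough to show the following.

\begin{claim*}
Let $L \subset R$ be a finitely generated additive subgroup, and let $(a_\mu)_{\mu \in L}$ be elements of $R$ tending to zero. If $\sum_\mu a_\mu\, p(\mu) = 0$ for all polynomials $p$, then all $a_\mu$ vanish.
\end{claim*}

We use induction on the rank of $L$, the case of rank $0$ being clear. After rescaling, we may assume that the least valuation attained on $L$ is $0$. Taking the constant term is then a nonzero homomorphism $L \rightarrow \bC$, $\mu \mapsto \bar\mu$. Its kernel $L'$ has smaller rank.

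Fix a coset $\mu_0 + L'$, an integer $j \geq 0$, and a constant $C$. Let $F$ be the finite set of those $\mu$ for which $\val(a_\mu) < C$. Choose a polynomial $h$ with complex coefficients, such that $h-1$ vanishes to high order at $\bar\mu_0$, and $h$ vanishes to high order at the other points $\bar\mu$, $\mu \in F$. Writing $\chi$ for the indicator function of the coset, we get
\[
\sum_{\mu \in \mu_0+L'} a_\mu \mu^j = \sum_{\mu \in L} a_\mu \mu^j\,(\chi(\mu) - h(\mu)).
\]
The terms with $\mu \notin F$ have valuation at least $C$, because $\val(h(\mu)) \geq 0$. So do those with $\mu \in F$, if the order of vanishing is high enough. Since $C$ was arbitrary, the left hand side is zero. After translation by $\mu_0$, the induction hypothesis applies.
\end{proof}

\subsection{Bimodules}
Let $A$ be a small, cohomologically unital, proper $A_\infty$-category over $R$. We pass to a minimal model, so that its morphism spaces are finite-dimensional. Write $\Delta$ for the diagonal bimodule, and $\HH^*(A) = H^*(\hom(\Delta,\Delta))$.

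A {\em family of bimodules} over a commutative $R$-algebra $\OO$ is a cohomologically unital $A_\infty$-bimodule $P$, whose underlying spaces $P(X,Y)$ are projective $\OO$-modules, and whose structure maps are $\OO$-linear. It is {\em finite} if each $P(X,Y)$ is finitely generated. Tensor products $P \otimes P'$ are formed by the bar construction over $\OO \otimes A$. A family is {\em invertible} if it has a two-sided inverse for that product, up to quasi-isomorphism. The quasi-isomorphism classes of invertible bimodules over $R$ form the group $\DPic(A)$.

Suppose that $\OO = \OO_Q$. Since this ring has finite global dimension, quasi-isomorphisms between complexes of projective modules are homotopy equivalences, and hence survive any base change. Moreover, such a complex is homotopy equivalent to a finitely generated one whenever its cohomology is finitely generated. To see that, map a finitely generated free module onto the cohomology, take the cone, and use induction on the projective dimension of the cohomology. Now, tensoring with an invertible family preserves compact modules, and $A$ is proper. Hence an invertible family has finitely generated cohomology, and by homotopy transfer we can always take it to be finite.

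Let $\partial$ be a derivation of $\OO$. Choose connections along $\partial$ on the modules $P(X,Y)$, and differentiate the structure maps. As in \cite[(1j)]{seidel}, this defines the {\em deformation class}
\[
\Def_\partial(P) \in H^1(\hom(P,P)).
\]
It is independent of the choices, linear in $\partial$, and compatible with any base change which intertwines the derivations. There are also left and right actions $\ell_P,\rho_P: \HH^*(A) \rightarrow H^*(\hom(P,P))$, coming from $\Delta \otimes P \simeq P \simeq P \otimes \Delta$. They agree for $P = \Delta$, and we have
\begin{equation}\label{eq:leibniz}
\begin{gathered}
\Def_\partial(P \otimes P') = \Def_\partial(P) \otimes 1 + 1 \otimes \Def_\partial(P'), \\
\ell_{P \otimes P'} = \ell_P \otimes 1, \qquad \rho_{P \otimes P'} = 1 \otimes \rho_{P'}, \qquad \rho_P \otimes 1 = 1 \otimes \ell_{P'}.
\end{gathered}
\end{equation}
The first line is the Leibniz rule for the tensor product connection. The second follows from associativity.

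\subsection{Truncation}
Because $A$ is not assumed to be smooth, morphism complexes between bimodules have no finiteness properties. We remedy that as follows. Let $\alpha$ consist of a finite set of objects and an integer $d$. Write $\hom_\alpha(P,P')$ for the quotient of $\hom(P,P')$ which retains only the components involving those objects, and having at most $d$ inputs from $A$. The differential and composition descend to these quotients. For finite families, $\hom_\alpha(P,P')$ is a finitely generated projective complex, and it commutes with base change. The $\alpha$ form a directed set, and $\hom = \varprojlim \hom_\alpha$.

\begin{lemma}\label{th:truncate}
(i) Any finite-dimensional subspace of $\HH^1(A)$ injects into $H^1(\hom_\alpha(\Delta,\Delta))$ for some $\alpha$.

(ii) Let $P,P'$ be finite bimodules over $R$ which are isomorphic in the category $H^0(\hom_\alpha)$, for every $\alpha$. Then $P \simeq P'$.
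\end{lemma}

\begin{proof}
Inverse limits of finite-dimensional vector spaces are exact. Hence $H^*(\hom) = \varprojlim H^*(\hom_\alpha)$, which implies (i).

For (ii), let $I_\alpha \subset H^0(\hom_\alpha(P,P'))$ be the set of isomorphisms. It is a nonempty torsor under the algebraic group $H^0(\hom_\alpha(P,P))^\times$. Consider the collection consisting of the empty set and of all orbits of closed subgroups in $I_\alpha$. This collection is closed under intersections, and satisfies the descending chain condition. The transition maps take its members to members, and their fibres are members. By \cite[III, \S 7.4, Theorem 1]{bourbaki}, $\varprojlim I_\alpha$ is nonempty. An element of it is represented by a bimodule map which is a quasi-isomorphism on each $P(X,Y)$.
\end{proof}

\subsection{Comparing fibres}
The next two results apply to either of the following kinds of objects:
\begin{itemize}
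\item[(a)] finite families of bimodules, with morphism complexes $\hom_\alpha$ for a fixed $\alpha$;
\item[(b)] perfect families of $A$-modules, in the sense of \cite[(1f)]{seidel}.
\end{itemize}
In both cases, morphism complexes commute with base change, and up to homotopy they are summands of finitely generated projective complexes. A {\em triple} $\TT = (X_0,X_1,b)$ consists of two objects and a class $b \in H^0(\hom(X_0,X_1))$. An isomorphism $\TT \cong \TT'$ is a pair of isomorphisms $\phi_i: X_i \rightarrow X_i'$ in the cohomological category, such that $\phi_1 b = b' \phi_0$. Multiplying $b$ by a unit does not change the isomorphism class. A single object $X$ is regarded as the triple $(X,X,\mathit{id})$.

\begin{lemma}\label{th:generic}
Let $\TT,\TT'$ be triples over a Noetherian domain $\OO \supset R$. There is a nonzero $g \in \OO$ for which one of the following holds. Either the triples are isomorphic over $\OO[1/g]$, or they are non-isomorphic after base change along every homomorphism from $\OO[1/g]$ to a field.
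\end{lemma}

\begin{proof}
After inverting an element, each morphism complex between the four objects is homotopy equivalent to its cohomology, and that cohomology is free. We can also arrange that the map $(\phi_0,\phi_1) \mapsto \phi_1 b - b'\phi_0$ has free cokernel and free kernel $W$. Then $W$ commutes with base change.

The map $\phi_i$ is an isomorphism if and only if composition with it is bijective on morphisms out of $X_i$, and on those out of $X_i'$. Hence an element of $W$ is an isomorphism exactly when a certain polynomial $D$ takes an invertible value on it. Here $D$ is a product of determinants, or zero if the ranks do not match. If $D = 0$, the second alternative holds. Otherwise $D$ takes a nonzero value, since $R$ is infinite, and we invert that value.
\end{proof}

Now fix a derivation $\partial$. In case (a), consider objects with $\Def_\partial = 0$. In case (b), fix $x \in \HH^1(A)$ and consider objects which {\em follow $x$}, meaning that their deformation class is the one induced by $x$. Choose a cochain witnessing the relevant equality for each object. Then the cohomological morphism spaces acquire connections $\nabla$ along $\partial$, which are derivations for composition \cite[(1h)]{seidel}. In case (a), $\nabla$ is just the commutator with connections on the bimodules, and that operation descends to $\hom_\alpha$. The formulae make sense over any ring with a derivation, and are compatible with base change. We call a triple of such objects {\em parallel} if $\nabla b \in \OO\, b$.

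\begin{proposition}\label{th:transport}
Let $\OO = \OO_Q[1/g]$, and let $c$ be irrational. Suppose that $\TT,\TT'$ are triples over $\OO$ which are parallel along $\partial_c$ (for the same $x$, in case (b)). If their fibres are isomorphic at one point of $\{g \neq 0\}$, they are isomorphic at all such points.
\end{proposition}

\begin{proof}
Take any point $s$ with $g(s) \neq 0$, and change base along \eqref{eq:taylor}. This map extends to $\OO$, and intertwines $\partial_c$ with $d/dt$. A finitely generated $R[[t]]$-module with a connection is free, and has a horizontal basis. Hence the cohomological category on our four objects is obtained by extension of scalars from its horizontal part, and that part is the category of fibres at $s$. The classes $b,b'$ become horizontal after multiplication by units.

By Lemma \ref{th:generic} for the ring $R$, it follows that $\TT_s \cong \TT'_s$ if and only if the triples are isomorphic over $R((t))$. By Lemma \ref{th:kronecker}, the map $\OO \rightarrow R((t))$ is injective. So this happens exactly when the first alternative of Lemma \ref{th:generic} holds for $\OO$, and that condition does not involve $s$.
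\end{proof}

\begin{corollary}\label{th:rigid}
Let $P$ be a finite family of bimodules over $\OO_Q$. If $\Def_{\partial_c}(P) = 0$ for a single irrational $c$, all fibres of $P$ are quasi-isomorphic.
\end{corollary}

\begin{proof}
For each $\alpha$, apply Proposition \ref{th:transport} to $P$ and the constant family with fibre $P_s$. Then use Lemma \ref{th:truncate}(ii).
\end{proof}

\section{Flows}\label{sec:flows}

Throughout this section, we fix a finite-dimensional subspace $V \subset \HH^1(A)$. All the notions introduced here depend only on $V$ and on the category $A^{\mathit{perf}}$ of perfect modules. This is because a Morita equivalence identifies families of bimodules, compatibly with tensor products and deformation classes.

\subsection{Integral classes}

\begin{definition}\label{th:flow}
A {\em flow} over $Q \subset \bR^n$, with {\em velocity} $(x_1,\dots,x_n) \in V^n$, is an invertible family $P$ over $\OO_Q$ such that $\ell_P = \rho_P$ on $V$, and
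\[
\Def_{\partial_c}(P) = \rho_P\big(\textstyle\sum_i c_ix_i\big) \quad \text{for all } c \in R^n.
\]
A class $x \in V$ is {\em integral} if it is the velocity of a flow over $[-\epsilon,\epsilon]$, for some $\epsilon>0$, whose fibre at $1$ is quasi-isomorphic to $\Delta$. The set of integral classes is denoted by $\Lambda$.
\end{definition}

By \eqref{eq:leibniz}, a tensor product of flows is a flow, and the velocities add. The inverse $P'$ of a flow $P$ is a flow with the opposite velocity. This follows by applying \eqref{eq:leibniz} to $P \otimes P' \simeq \Delta$, since tensoring with $P$ is fully faithful. In particular, $\Lambda$ is a subgroup of $V$. Flows can also be pulled back along monomial maps and translations, and the velocity then transforms by the chain rule.

Suppose that two flows over $Q$ have the same velocity, and that they agree at one point. Applying Corollary \ref{th:rigid} to their quotient shows that they agree at every point. We refer to this as {\em uniqueness of flows}.

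\begin{lemma}\label{th:phi}
There is a unique homomorphism $\Phi: \Lambda \otimes_\bZ R^\times \rightarrow \DPic(A)$ such that $\Phi(x \otimes s) = [P_s]$, whenever $P$ is a flow for $x$ as in Definition \ref{th:flow} and $|\val(s)|$ is small. Given $x_1,\dots,x_n \in \Lambda$, every point of $\bR^n$ lies in the interior of a box which carries a flow with velocity $(x_1,\dots,x_n)$ and fibres $\Phi(\sum_i x_i \otimes s_i)$.
\end{lemma}

\begin{proof}
Write $P^x$ for a flow associated to $x$. By uniqueness of flows, its fibres are independent of the choice. For the same reason, if $s$ and $s'$ have small valuation,
\[
P^x_{ss'} \simeq P^x_s \otimes P^x_{s'}, \qquad
P^{x+x'}_s \simeq P^x_s \otimes P^{x'}_s, \qquad
P^x_s \otimes P^{x'}_{s'} \simeq P^{x'}_{s'} \otimes P^x_s.
\]
The group $R^\times$ is the product of $\hbar^{\bR} \cong \bR$ and the subgroup of elements of valuation zero. Hence the local homomorphism $s \mapsto [P^x_s]$ extends uniquely to $R^\times$. The other two relations show that these extensions combine to give $\Phi$.

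Near the origin, the required flow is $P^{x_1}_{z_1} \otimes \cdots \otimes P^{x_n}_{z_n}$. To obtain one near any other point, translate it, and tensor it with the appropriate fixed bimodule in the image of $\Phi$.
\end{proof}

\begin{definition}
The {\em flux group} of $(A,V)$ is $\Gamma = \val(\ker \Phi) \subset \Lambda \otimes_\bZ \bR$.
\end{definition}

\subsection{Discreteness}
We identify tangent vectors at a point $s$ with vectors $c \in R^n$, through $g \mapsto (\partial_c g)(s)$.

\begin{lemma}\label{th:tangent}
Let $P$ be a flow over $Q$, with velocity $(x_1,\dots,x_n)$. Let $W \subset \mathit{Spec}(\OO_Q)$ be an irreducible component of the Zariski closure of $\{s : P_s \simeq \Delta\}$. Then there is a point $s \in W$ such that $\sum_i c_ix_i = 0$ for all $c$ in the Zariski tangent space $T_sW$.
\end{lemma}

\begin{proof}
Choose $\alpha$ as in Lemma \ref{th:truncate}(i), for our subspace $V$. Apply Lemma \ref{th:generic} to $P$ and the constant family $\Delta$, over the coordinate ring of $W$. The points with $P_s \simeq \Delta$ are dense, which excludes the second alternative. So the two families are isomorphic in $H^0(\hom_\alpha)$ over a nonempty open subset of $W$. Choose $s$ in that subset, with $P_s \simeq \Delta$.

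A vector $c \in T_sW$ determines a first order deformation $\tilde{P}$ of $P_s$, over $R[\varepsilon]/\varepsilon^2$. Consider the exact sequence
\[
0 \rightarrow \hom_\alpha(P_s,P_s) \xrightarrow{\ \varepsilon\ } \hom_\alpha(P_s \otimes R[\varepsilon]/\varepsilon^2,\,\tilde{P}) \longrightarrow \hom_\alpha(P_s,P_s) \rightarrow 0.
\]
Up to sign, its connecting map takes the identity to the derivative of the structure maps, whose class is the image of $\rho_{P_s}(\sum_i c_ix_i)$. On the other hand, $\tilde{P}$ is isomorphic to a constant family in $H^0(\hom_\alpha)$, so the identity lifts to a cocycle. Hence $\sum_i c_ix_i$ maps to zero in $H^1(\hom_\alpha(P_s,P_s)) \cong H^1(\hom_\alpha(\Delta,\Delta))$. By the choice of $\alpha$, it vanishes.
\end{proof}

\begin{theorem}\label{th:main}
Let $A$ be any proper $\bZ/2$-graded $A_\infty$-category over $R$, and $V \subset \HH^1(A)$ a finite-dimensional subspace. Then:
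\begin{itemize}
\item[(i)] $\Lambda \otimes_\bZ R \rightarrow V$ is injective;
\item[(ii)] $\Lambda$ is a finitely generated free abelian group;
\item[(iii)] only finitely many elements of $\ker\Phi$ have their valuation in any given bounded subset of $\Lambda \otimes \bR$. In particular, $\Gamma$ is discrete.
\end{itemize}
\end{theorem}

\begin{proof}
Any element of $\Lambda \otimes R$ can be written as $\sum_i x_i \otimes c_i$ with $c$ irrational: choose a basis of the additive group generated by its coefficients. Suppose that $\sum_i c_ix_i = 0$ in $V$. Take the flow with velocity $(x_1,\dots,x_n)$ over a box around the origin. It satisfies $\Def_{\partial_c} = 0$, so by Corollary \ref{th:rigid}, all its fibres are quasi-isomorphic to $\Delta$. Lemma \ref{th:tangent} then applies with $W = \mathit{Spec}(\OO_Q)$, and shows that all $x_i$ vanish. This proves (i).

In particular, $\Lambda$ has finite rank. Take a maximal $\bZ$-linearly independent subset $x_1,\dots,x_n$, and let $\Lambda_0$ be its span. Set
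\[
\Pi = \{s \in (R^\times)^n \,:\, \Phi(\textstyle\sum_i x_i \otimes s_i) = [\Delta]\}.
\]

\begin{claim*}
Only finitely many points of $\Pi$ lie over any bounded subset of $\bR^n$.
\end{claim*}

It suffices to consider a box as in Lemma \ref{th:phi}. If infinitely many points of $\Pi$ lay over it, their Zariski closure would have a component $W$ of positive dimension. All tangent spaces of $W$ are nonzero, so Lemma \ref{th:tangent} would give a nontrivial $R$-linear relation between the $x_i$. That contradicts (i).

Now write an arbitrary $x \in \Lambda$ as $\frac{1}{m}\sum_i a_ix_i$, with $a_i \in \bZ$. Put $\zeta = e^{2\pi \sqrt{-1}/m}$. Since $\sum_i x_i \otimes \zeta^{a_i} = mx \otimes \zeta = 0$, the point $(\zeta^{a_1},\dots,\zeta^{a_n})$ lies in $\Pi$. This defines an injection
\begin{equation}\label{eq:torsion}
\Lambda/\Lambda_0 \longrightarrow \{\text{torsion points of } \Pi\}.
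\end{equation}
Torsion points have valuation zero, so the target is finite, which proves (ii). Finally, (iii) is the Claim applied to a basis of $\Lambda$.
\end{proof}

From now on, we use (i) to regard $\Lambda \otimes \bR$ and $\Gamma$ as subgroups of $V$.

\subsection{Gradings}
The following observation shows that $\bZ$-graded categories have no flux in higher degrees.

\begin{lemma}\label{th:graded}
Suppose that $A$ is obtained by reducing the grading of a $\bZ$-graded category $A^{\mathit{gr}}$ with finite-dimensional Hochschild cohomology. Take $V = \bigoplus_j \HH^{2j+1}(A^{\mathit{gr}})$. Then $\Lambda$ is contained in the summand with $j = 0$.
\end{lemma}

\begin{proof}
A $\bZ/2$-graded family over $\OO$ is the same as a $\bZ$-graded family of $A^{\mathit{gr}}$-bimodules over $\OO[\beta^{\pm 1}]$, where $\beta$ has degree $2$. For $a \in R^\times$, base change along $\beta \mapsto a\beta$ preserves the diagonal, tensor products, and deformation classes. So it takes flows to flows. It acts on the summand $\HH^{2j+1}(A^{\mathit{gr}})\beta^{-j}$ of $V$ by $a^{-j}$. Hence $\Lambda$ is invariant under all these rescalings. But $\Lambda$ is countable, and the only countable orbits are the fixed points.
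\end{proof}

\subsection{Classes without periods}
To show that a class does not lie in $\Gamma$, it is enough to control its effect on certain triples of objects. Let $Y_m$ be the Tate elliptic curve with points $R^\times/\hbar^{m\bZ}$. We write $y$ for the coordinate on $R^\times$, so that $y\,\partial/\partial y$ is an invariant algebraic vector field on $Y_m$.

\begin{proposition}\label{th:aperiodic}
Let $x \in V$. Suppose that for arbitrarily large $m$, there is a nonempty affine open subset $S \subset Y_m$ and a triple $\TT$ of perfect families over $S$, with these properties:
\begin{itemize}
\item along $y\,\partial/\partial y$, both objects follow $x$, and $\TT$ is parallel;
\item if $y$ and $\hbar^j y$ lie in $S$, and the integer $j$ is not divisible by $m$, then $\TT_y \not\cong \TT_{\hbar^j y}$.
\end{itemize}
Then no nonzero integer multiple of $x$ lies in $\Gamma$.
\end{proposition}

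\begin{proof}
We write $\Lambda \otimes R^\times$ multiplicatively. Suppose that $kx = \val(\kappa)$, with $k \geq 1$ and $\kappa \in \ker\Phi$. Then $x \in \Lambda \otimes \bR$. Choose a basis $c_1,\dots,c_n$ for the subgroup of $\bR$ generated by $1$ and the coordinates of $x$. We then have
\[
x = \textstyle\sum_i c_ix_i, \quad 1 = \sum_i c_i\nu_i, \qquad \text{with } x_i \in \Lambda, \ \nu_i \in \bZ.
\]
For $t \in \bR$, set $s(t) = (\hbar^{tc_1},\dots,\hbar^{tc_n})$ and $\gamma(t) = \prod_i (x_i \otimes \hbar^{tc_i})$.

Fix $m$. Since $Y_m \setminus S$ is finite, we can find $y_0 \in \bC^\times$ such that $\hbar^t y_0 \in S$ for all $t$. The first step is to show that
\begin{equation}\label{eq:along}
\TT_{y_0} \otimes \Phi(\gamma(t)) \cong \TT_{\hbar^t y_0} \quad \text{for all } t.
\end{equation}
Take $t_0 \in \bR$, a small box $Q$ around $t_0c$, and the flow $P$ over it with velocity $(x_1,\dots,x_n)$ from Lemma \ref{th:phi}. Along $\partial_c$, the triple $\TT_{y_0} \otimes P$ follows $x$ and is parallel \cite[(1j)]{seidel}. Next, consider the map $y = y_0z_1^{\nu_1}\cdots z_n^{\nu_n}$, which intertwines $\partial_c$ with $y\,\partial/\partial y$. On points over $Q$, it misses some $p \in Y_m$, so regular functions on $Y_m \setminus \{p\}$ pull back to $\OO_Q$. Choose a principal open subset of $Y_m \setminus \{p\}$ which lies in $S$ and contains $\hbar^{t_0}y_0$. Then $\TT$ pulls back to a parallel triple over some $\OO_Q[1/g]$, where $g(s(t)) \neq 0$ for all $t$ close to $t_0$. By Proposition \ref{th:transport}, \eqref{eq:along} holds either for all such $t$ or for none. It holds for $t = 0$, hence for all $t$.

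The element $h = \gamma(k)\kappa^{-1}$ has valuation zero, and does not depend on $m$. From \eqref{eq:along} we get, for $j \in \bZ$,
\begin{equation}\label{eq:period}
\TT_{y_0} \otimes \Phi(h^j) \cong \TT_{y_0} \quad \Longleftrightarrow \quad m \mid jk.
\end{equation}
Use a basis of $\Lambda$ to regard $h$ as a point over the box $\{0\}$. Let $P$ now be a flow over that box whose fibres are given by $\Phi$. For $d \geq 1$, let $W_d$ be the Zariski closure of $h^{d\bZ}$ in $\mathit{Spec}(\OO_{\{0\}})$. That space is Noetherian, so we can fix a $d$ for which $W_d$ is minimal. Then $W_{dm} = W_d$ for all $m$. Since translation by $h^d$ preserves $W_d$, both $h^{dm\bZ}$ and $h^{d+dm\bZ}$ are dense in it.

Apply Lemma \ref{th:generic} on a component of $W_d$, to $\TT_{y_0} \otimes P$ and the constant triple $\TT_{y_0}$. They are isomorphic at the points of $h^{dm\bZ}$, hence on a nonempty open subset, hence at some point of $h^{d+dm\bZ}$. By \eqref{eq:period}, $m$ divides $dk$. This is impossible for large $m$.
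\end{proof}

\section{Symplectic manifolds}\label{sec:symplectic}

We use the framework of \cite[(5a), (5b)]{seidel}. Take a closed symplectic manifold $M$, an element $\lambda \in R$ with $\val(\lambda) > 0$ (including $\lambda = 0$), and an idempotent $e$ in the even quantum cohomology $\QH^0(M)$. To these data one associates a proper $\bZ/2$-graded $A_\infty$-category $\Fuk(M)_{\lambda,e}$, together with an open-closed string map
\begin{equation}\label{eq:oc}
e\,\QH^*(M) \longrightarrow \HH^*(\Fuk(M)_{\lambda,e}).
\end{equation}
Both are natural under symplectic isomorphisms. Nothing more is needed for the definition of our groups.

\subsection{The flux groups}
Let $e$ be a primitive idempotent. Quantum multiplication by $c_1(M)$ has a single eigenvalue $\lambda_e$ on $e\,\QH^0(M)$. This has positive valuation, since the classical product with $c_1(M)$ is nilpotent. If \eqref{eq:oc} is injective in odd degree for $\lambda = \lambda_e$, we apply Section \ref{sec:flows} to $A = \Fuk(M)_{\lambda_e,e}$ and $V = e\,\QH^1(M)$, and call the resulting groups $\Lambda_e$ and $\Gamma_e$. Otherwise, we set $\Lambda_e = \Gamma_e = 0$.

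\begin{definition}
The {\em quantum flux group} of $M$ is $\Gamma(M) = \bigoplus_e \Gamma_e \subset H^{\mathit{odd}}(M;R)$. The {\em flux group of degree $2k-1$ and weight $w$} is
\[
\Gamma^{2k-1}_w(M) = \{a \in H^{2k-1}(M;\bR) \,:\, \hbar^{-w}a \in \Gamma(M)\}.
\]
We write $\Gamma^{2k-1}(M) \subset H^{2k-1}(M;\bR)$ for the sum of these groups over all $w \in \bR$.
\end{definition}

\begin{theorem}\label{th:real}
The sum defining $\Gamma^{2k-1}(M)$ is direct, and it is a discrete subgroup of $H^{2k-1}(M;\bR)$. All these groups are invariant under symplectic isomorphisms.
\end{theorem}

\begin{proof}
Invariance is clear from the construction. By Theorem \ref{th:main}(iii), $\bZ$-linearly independent elements of $\Gamma(M)$ are independent over $\bR$ in $\bigoplus_e \Lambda_e \otimes \bR$. By Theorem \ref{th:main}(i), they are then independent over $R$ in $H^{\mathit{odd}}(M;R)$.

Each $\Gamma_w^{2k-1}(M)$ embeds into $\Gamma(M)$, so it has a finite basis $(a_{w,i})$. The elements $\hbar^{-w}a_{w,i}$, for all $w$ and $i$ together, are independent over $\bZ$, as one sees by comparing powers of $\hbar$. So they are independent over $R$. It follows that the $a_{w,i}$ are independent over $\bR$, which proves both claims.
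\end{proof}

\subsection{Tori}
Let $Z = T^a \times K^b$. Write $Y = Y_1$ for the mirror of $T$, and $X$ for that of $K$. We quote two facts from \cite{seidel}.

First, $\Fuk(Z)_0$ is split-generated by graded product Lagrangian submanifolds. It is Morita equivalent to $D^b\mathit{Coh}(Y^a \times X^b)$ with its grading reduced to $\bZ/2$, and the open-closed string map becomes an isomorphism of $\bZ$-graded spaces. This is the product argument of \cite{as}, in the form given in \cite[Examples 3.22, 3.23, and the proof of Proposition 5.20]{seidel}.

Secondly, consider the following two families of Fourier-Mukai kernels on $Y$, both parametrized by $Y$ itself: the translations, and the tensor products with line bundles of degree zero. Their deformation classes along $y\,\partial/\partial y$ are the images of a basis of $H^1(T;\bZ)$, see \cite[(2g), (2h), (2j)]{seidel}.

\begin{lemma}\label{th:tori}
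For $Z = T^a \times K^b$, both $\Lambda$ and $\Gamma$ are equal to $H^1(Z;\bZ)$.
\end{lemma}

\begin{proof}
Let one of the two families act on one factor of $Y^a \times X^b$. This gives an invertible family $P$ of bimodules over any affine open subset of $Y$. Because the category is smooth, $\ell_P$ and $\rho_P$ both identify $H^*(\hom(P,P))$ with the trivial bundle having fibre $\HH^*$. The matrix $\rho_P^{-1}\ell_P$ is a regular function on the complete curve $Y$, hence is the identity. Pulling back to a thin annulus in $R^\times$ therefore yields a flow.

It follows that $H^1(Z;\bZ) \subset \Lambda$. Moreover, $\Phi$ is given on $H^1(Z;\bZ) \otimes R^\times$ by the uniformization map to $(Y \times \mathit{Pic}^0(Y))^a$, followed by the action of that group. This action is faithful even after reducing the grading. Indeed, an element with nontrivial translation part takes a skyscraper sheaf to an orthogonal object, and a nontrivial line bundle of degree zero has no cohomology. So the kernel is exactly $H^1(Z;\bZ) \otimes \hbar^{\bZ}$.

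By Lemma \ref{th:graded} and Theorem \ref{th:main}(i), the subgroup $H^1(Z;\bZ) \subset \Lambda$ has full rank. The kernel we just computed is torsion-free, so \eqref{eq:torsion} shows that this subgroup is all of $\Lambda$. Taking valuations gives $\Gamma$.
\end{proof}

This agrees with the classical flux group of $Z$, which is generated by the rotations of the torus factors.

\subsection{Blowing up}
Let $B$ be the blowup of $K^n$, with small parameter $\delta$, along a symplectic submanifold $Z$ of codimension $2r$. Put $w = 2\pi\delta$. We consider three cases:
\begin{itemize}
\item $B_k$, where $Z = T^k \subset K^k$ and $r = k$ is even;
\item $B^{\mathit{triv}}$, where $Z = T^2 \times K^2 \subset K^7$ and $r = 8$;
\item $B^{\mathit{tw}}$, where $Z = T \times E \subset K^7$ and $r = 8$.
\end{itemize}
The last two are the manifolds from \cite[(5f)]{seidel}, where $B^{\mathit{tw}}$ is called $B$. Here $E$ is the symplectic mapping torus of $f \times f$ on $K^- \times K$, and $f$ is the product of two Dehn twists from \cite[(3h)]{seidel}. The symplectic forms on $B^{\mathit{triv}}$ and $B^{\mathit{tw}}$ are cohomologous and deformation equivalent.

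All three cases satisfy \cite[Assumption 5.8]{seidel}. For $B_k$, the normal bundle is trivial, and the conditions on Chern classes and dimensions are immediate. The required vanishing of Gromov-Witten invariants holds as in \cite[Lemma 5.18]{seidel}: the blowdown map is pseudo-holomorphic for a structure on $K^k$ which has no non-constant spheres.

Let $u$ be minus the Poincar\'e dual of the exceptional divisor. Then $c_1(B) = (r-1)u$, and the odd cohomology of $B$ is $\bigoplus_{j=1}^{r-1} u^jH^{\mathit{odd}}(Z)$. By \cite[Lemma 5.9]{seidel}, for odd $v$ we have
\[
u \ast u^jv = u^{j+1}v \quad (j < r-1), \qquad u \ast u^{r-1}v = -\hbar^w uv.
\]
For each root $\lambda$ of $\lambda^{r-1} = -\hbar^w$, there is a primitive idempotent $e_\lambda$ which projects to the $\lambda$-eigenspace of $u\ast$. These eigenspaces contain all the odd cohomology. Set
\begin{equation}\label{eq:x}
x_\lambda(v) = \lambda^{-1}\,(uv) \ast e_\lambda = \frac{1}{r-1}\sum_{j=1}^{r-1}\lambda^{-j}u^jv.
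\end{equation}
By \cite[Lemma 5.14]{seidel}, there is a full and faithful functor
\begin{equation}\label{eq:functor}
\Fuk(Z)_0^{\mathit{perf}} \longrightarrow \Fuk(B)^{\mathit{perf}}_{(r-1)\lambda,\,e_\lambda},
\end{equation}
which relates the Hochschild classes of $v$ and $x_\lambda(v)$. For $B_k$ and $B^{\mathit{triv}}$, it is a quasi-equivalence \cite[Addendum 5.15]{seidel}.

\begin{corollary}\label{th:examples}
Let $B$ be $B_k$ or $B^{\mathit{triv}}$. Then
\[
\Gamma^{2r-1}(B) = \Gamma^{2r-1}_w(B) = u^{r-1}H^1(Z;\bZ),
\]
and the flux groups in all other degrees vanish.
\end{corollary}

\begin{proof}
By \eqref{eq:functor} and Lemma \ref{th:tori}, $\Gamma(B)$ consists of the sums $\sum_\lambda x_\lambda(v_\lambda)$ with $v_\lambda \in H^1(Z;\bZ)$. Write $\lambda = -\zeta\hbar^{w/(r-1)}$, where $\zeta^{r-1} = 1$. By \eqref{eq:x}, the component of such a sum in degree $2j+1$ is a nonzero multiple of $u^j\sum_\zeta \zeta^{-j}v_\lambda$.

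For $0<j<r-1$, the sums $\sum_\zeta \zeta^{-j}v_\lambda$ belonging to $j$ and $r-1-j$ are complex conjugate. These two indices are distinct, because $r-1$ is odd. Hence an element concentrated in a single degree has no components with $j<r-1$, which means that $v_\lambda = v$ is independent of $\lambda$. In that case,
\begin{equation}\label{eq:trace}
\textstyle\sum_\lambda x_\lambda(v) = -\hbar^{-w}u^{r-1}v. \qedhere
\end{equation}
\end{proof}

\subsection{Mapping tori}
It remains to consider $B^{\mathit{tw}}$. The manifold $E$ fibres over a torus with coordinates $(p,q)$, and has its monodromy in the $p$-direction. After a Hamiltonian perturbation, we may assume that all periodic points of $f$ are nondegenerate.

\begin{lemma}\label{th:covers}
In $\Fuk(B^{\mathit{tw}})_{7\lambda,\,e_\lambda}$, the class $x_\lambda([dq])$ admits a triple as in Proposition \ref{th:aperiodic}, for every $m \geq 2$.
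\end{lemma}

\begin{proof}
For $m = 2$, this is the construction of \cite[(4e)]{seidel}. We go through it for general $m$.

Let $\tilde{E} \rightarrow E$ be the $m$-fold cyclic cover in the $p$-direction. It is the mapping torus of $f^m \times f^m$ over a base of area $m$. Hence \cite[Corollaries 4.9 and 4.13]{seidel} apply to it, after substituting $\hbar^m$ for $\hbar$. They provide two perfect families over an affine open subset of $Y_m$, both following $[dq]$. Their fibres at $y$ are Lagrangian submanifolds lying over the circle $\{p = \val(y)\}$, which are fibrewise the graph of $f^m$ and the diagonal. The Floer cohomology between them is $H^*(S^1;R) \otimes \mathit{HF}^*(f^m)$. For any line $L$ in a graded piece of $\mathit{HF}^*(f^m)$, there is a line bundle of morphisms with fibres $H^1(S^1;R) \otimes L$, which is preserved by the connection. We shift one of the families, and shrink the open subset until the line bundle is trivial. The result is a parallel triple.

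The Lagrangian submanifolds used in this construction lie over straight circles, and their fibres are invariant under $f \times f$. Each of them therefore covers an embedded submanifold of $E$, and the pushforward functor of \cite[(3e)]{seidel} applies. It yields a parallel triple on $E$ which follows $[dq]$. The pushed forward objects at $y$ and $\hbar y$ are the same. The two identifications of their Floer cohomology with $H^*(S^1;R) \otimes \mathit{HF}^*(f^m)$ differ by the covering transformation, which is $f \times f$ on the fibres. As in \cite[Lemma 4.16]{seidel}, that acts by the generator $C$ of the standard $\bZ/m$-action on $\mathit{HF}^*(f^m)$. So, passing from $y$ to $\hbar^jy$ replaces $L$ by $C^{\pm j}L$.

By \cite[Lemma 3.26]{seidel}, some graded piece of $\mathit{HF}^*(f^m)$ contains the regular representation of $\bZ/m$. Choose $L$ in it with trivial stabilizer. An automorphism of either object is a nonzero scalar plus terms of positive degree. Such automorphisms cannot take a homogeneous line to a different line of the same degree. Hence the triples at $y$ and $\hbar^jy$ are non-isomorphic unless $m \mid j$, even after reducing the grading.

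Finally, take the product with a fixed circle in $T$, which does not affect the last argument, and apply \eqref{eq:functor}. As in \cite[proof of Proposition 5.19]{seidel}, the image is a parallel triple following $x_\lambda([dq])$. Since the functor is full and faithful, non-isomorphic triples remain so.
\end{proof}

\begin{corollary}\label{th:pair}
$\Gamma^{15}_w(B^{\mathit{triv}})$ is the lattice $u^7H^1(Z;\bZ) \cong \bZ^4$, whereas $\Gamma^{15}_w(B^{\mathit{tw}})$ meets the corresponding lattice in a subgroup of infinite index.
\end{corollary}

\begin{proof}
The first part is Corollary \ref{th:examples}. Suppose that a nonzero integer multiple of $u^7[dq]$ lies in $\Gamma^{15}_w(B^{\mathit{tw}})$. By \eqref{eq:trace}, the same multiple of $x_\lambda([dq])$ lies in $\Gamma_{e_\lambda}$. In particular that group is nonzero, so it is the flux group of $\Fuk(B^{\mathit{tw}})_{7\lambda,\,e_\lambda}$. This contradicts Lemma \ref{th:covers} and Proposition \ref{th:aperiodic}.
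\end{proof}

In both manifolds, the lattice in question is $(c_1/7)^6 \cup H^3(B;\bZ)$, so it is preserved by any deformation equivalence. Hence, as stated in the Introduction, higher flux groups of simply connected manifolds are not determined by the deformation class and cohomology class of the symplectic form.

\end{document}
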